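\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\g}{\mathsf g}
\newcommand{\p}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
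\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Triality and level reciprocity]{Triality and level reciprocity in twisted moments of Bessel periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To any automorphic form on the split group $\GSO_8$ over a number field, and to any three ideals prime to its level, we attach three moments over the spectrum of $\GL_2$, and we prove that they are equal. In each moment one ideal is the twist and the other two make up the level. For a particular Eisenstein series, the equality of two of the moments is the level reciprocity of Andersen and K{\i}ral. The cuspidal case implies that every orthogonal cuspidal representation of $\GL_8$ with trivial central character has infinitely many cuspidal $\PGL_2$ twists with nonzero central $L$-value.
\end{abstract}

\maketitle

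\section{Introduction}

Let $\pi$ be an automorphic representation of the split group $\PGSO_8$, and take pairwise coprime positive integers $a,b,c$. Triality provides three Bessel periods $\mathcal P_1(f),\mathcal P_2(f),\mathcal P_3(f)$ that pair $\pi$ with a form $f$ on $\PGL_2$. We prove an exact identity of the shape
\begin{equation}\label{eq:shape}
\sum_{f\text{ level }bc}\lambda_f(a)\mathcal P_1(f)
\ \leadsto\sum_{f\text{ level }ca}\lambda_f(b)\mathcal P_2(f)
\ \leadsto\sum_{f\text{ level }ab}\lambda_f(c)\mathcal P_3(f).
\end{equation}
Here $\lambda_f$ denotes Hecke eigenvalues, and every sum includes the continuous spectrum. The precise version, Theorem~\ref{thm:main}, holds over any number field and needs neither coprimality of $a,b,c$ nor cuspidality of $\pi$. According to the refined Gan--Gross--Prasad conjecture \cite{Liu}, $\mathcal P_i(f)$ is essentially a square root of the degree $16$ central value $L(\frac12,\pi\times f,r_i\otimes\mathrm{std})$. Here $r_1,r_2,r_3$ are the eight-dimensional representations of $\mathrm{Spin}_8(\C)$.

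Our starting point is the theorem of Andersen and K{\i}ral \cite{AK}. For primes $p\ne q$ and a holomorphic eigenform $g$ of level one, it reads
\begin{equation}\label{eq:AK}
\sum_{f\text{ level }q}\omega_f\lambda_f(p)L(\tfrac12,f\times g)^2
\ \leadsto\sum_{f\text{ level }p}\omega_f\lambda_f(q)L(\tfrac12,f\times g)^2,
\end{equation}
with $\omega_f$ the Fricke sign. We show that this is the first arrow of \eqref{eq:shape} when $(a,b,c)=(p,q,1)$ and $\pi$ is induced from the representation $g\boxplus g$ of $\GL_4$.

Several relatives of \eqref{eq:AK} are known. Kuznetsov and Motohashi \cite{Mo} treated the fourth moment. Blomer and Khan \cite{BK} and Nunes \cite{Nu} replaced $g\boxplus g$ by an isobaric sum of type $3+1$, and Blomer, Li and Miller \cite{BLM} replaced it, in level one, by a cusp form on $\GL_4$. Following Michel and Venkatesh \cite{MV}, Zacharias \cite{Za} derived level reciprocity over number fields from an integral of four $\GL_2$ forms. Humphries and Yang \cite{HY} and Yang \cite{Ya} have extended that approach to general levels and central characters. For moments over $\GL_n$, see Jana and Nunes \cite{JN}.

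In the formulas over $\GL_2$ just listed, the fixed object is a form on $\GL_4$ or a collection of forms on $\GL_2$. In terms of $L$-functions, these correspond to parameters lying in proper subgroups of $\mathrm{Spin}_8(\C)$, of type $\GL_4$ or $\SL_2^4$. Our identity imposes no such restriction, and it enlarges the exchange of $p$ and $q$ to a symmetry of three parameters. The added generality has an arithmetic consequence. Blomer, Li and Miller ask whether a cuspidal representation of $\GL_n$ has a self-dual cuspidal $\GL_m$ twist with nonzero central value, and they settle $(n,m)=(4,2)$ for self-dual forms of level one. Theorem~\ref{thm:nonvanishing} settles $(n,m)=(8,2)$ for orthogonal forms with trivial central character, with no condition on the ramification or the infinity type.

The proof expands one functional in several ways, as advocated by Reznikov \cite{Re}. Our functional is the Fourier coefficient attached to the subregular nilpotent orbit of $D_4$, and the tool is the root exchange of Ginzburg, Rallis and Soudry \cite{GRS}. The idea of looking for triality behind \eqref{eq:AK} came from its role in the duality of $\mathrm{SU}(2)$ gauge theory with four flavours \cite{SW}.

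For general $\pi$ our formula is an identity of periods; we neither prove nor use the conjectural formula for $|\mathcal P_i(f)|^2$. Likewise the relation among the three weights is given by Fourier transforms of test vectors. We convert it into a Mellin--Barnes integral only in the case \eqref{eq:AK}.

\section{Statement of Results}

Let $F$ be a number field with adele ring $\A$ and standard additive character $\psi$. Additive measures are self-dual, and $[X]=X(F)\backslash X(\A)$. Let $S$ be a finite set of places containing the infinite places and the divisors of the different, and put $\Oh=\prod_{v\notin S}\mathcal O_v$. An \emph{integral idele} is an element of $\Oh\cap(\A^S)^\times$. Modulo units these are the nonzero ideals prime to $S$.

Let $G$ be the split group $\GSO_8$ or $\PGSO_8$. Its simple roots are $\alpha_0,\alpha_1,\alpha_2,\alpha_3$, with $\alpha_0$ at the branch point. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. Fix Chevalley generators $e_n,\bar e_n$ for $0\le n\le3$, and put
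\[
e_{0i}=[e_0,e_i],\quad x_n(t)=\exp(te_n),\quad \bar x_n(t)=\exp(t\bar e_n),\quad x_{0i}(t)=\exp(te_{0i}).
\]
For $X$ in the Lie algebra, $X_i$ and $X_{0i}$ are the coefficients of $e_i$ and $e_{0i}$. Choose a cocharacter $\mu_i$ whose pairings with $(\alpha_0,\alpha_i,\alpha_j,\alpha_k)$ are $(-1,0,1,1)$. Then $\nu_i=\mu_i+\alpha_0^\vee$ has pairings $(1,-1,0,0)$. Let $P_i$ be the standard maximal parabolic subgroup omitting $\alpha_i$.

Let $U_i$ be the unipotent radical of the standard parabolic subgroup whose Levi factor has simple roots $\alpha_j,\alpha_k$. Define a character of $[U_i]$ by
\[
\theta_i(\exp X)=\psi(-X_i+X_{0j}-X_{0k}),
\]
and a homomorphism $\iota_i:\GL_2\to G$ by
\[
\iota_i\mat1x01=x_j(x)x_k(x),\qquad \iota_i\mat10x1=\bar x_j(x)\bar x_k(x),\qquad \iota_i\mat y001=\mu_i(y).
\]
The abelianization of $U_i$ is the sum of the line through $e_i$ and the tensor product of the standard representations of the two copies of $\SL_2$. On the tensor product, $X_{0j}-X_{0k}$ is the alternating form. Hence $\iota_i(\GL_2)$ fixes $\theta_i$.

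Let $\pi=\pi_S\otimes\pi^S$ be a smooth admissible representation of $G(\A)$, Casselman--Wallach at infinity, with unitary central character. We assume given a continuous equivariant map from $\pi$ to the smooth automorphic forms, and we do not distinguish a vector from its image. We do not assume that $\pi$ is irreducible. For $\varphi\in\pi$ and integral ideles $b,c$, define the Bessel coefficients
\begin{align*}
\D_i\varphi(h)&=\int_{[U_i]}\varphi(u\,\iota_i(h))\overline{\theta_i(u)}\,du,\\
\D_i^{b,c}\varphi&=|bc|^{-5/2}\sum_{d\mid(b,c)}|d|^2\,\D_i\big(\nu_j(b)\nu_k(c)\alpha_0^\vee(d^{-1})\varphi\big),
\end{align*}
where $d$ runs over integral ideles modulo units. These are functions on $[\GL_2]$ with a unitary central character $\omega_i$. For any such function $\Phi$ we normalize the Fourier coefficients by
\[
\rho_\Phi(a)=|a|^{-1/2}\int_{F\backslash\A}\Phi\mat ax01\psi(-x)\,dx .
\]
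Thus $\rho_f(a)=\lambda_f(a)\rho_f(1)$ for a Hecke eigenform $f$ of level prime to $a$.

Let $\Phi=\D_i^{b,c}\varphi$. In \eqref{eq:E} we write down an incomplete Eisenstein series $\E_\Phi$ such that $\Phi-\E_\Phi$ decays rapidly. It depends only on the constant term of $\varphi$ along $P_i$, and it is zero if that constant term vanishes. Put
\[
\N^d(\Phi;a)=\sum_f\langle\Phi,f\rangle\rho_f(a),\qquad
\N^c(\Phi;a)=\int\sum_{f\in\mathcal B(\chi)}\langle\Phi-\E_\Phi,E(f)\rangle\rho_{E(f)}(a)\,d\chi .
\]
In the first sum $f$ runs over orthonormal bases of the cuspidal representations with central character $\omega_i$, so that $\langle\Phi,f\rangle$ is a Bessel period. In the second, $\chi$ runs over unitary idele class characters with the Plancherel Haar measure, $\mathcal B(\chi)$ is an orthonormal basis of the representation induced from $(\chi,\omega_i\chi^{-1})$, and $E(f)$ is the Eisenstein series. All bases consist of $K$-isotypic vectors. The complete moment is
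\[
\M(\Phi;a)=\N^d(\Phi;a)+\N^c(\Phi;a)+\rho_{\E_\Phi}(a).
\]

The role of the weight function is played by a vector in $\pi_S$. Let $Q$ be the standard parabolic subgroup whose Levi factor has the single simple root $\alpha_0$, and let $V$ be its unipotent radical. We identify $\SL_2$ with the subgroup generated by $x_0$ and $\bar x_0$. For a $3\times2$ matrix $A$ put
\[
\psi_A(\exp X)=\psi\Big(\sum_{n=1}^3(A_{n1}X_{0n}+A_{n2}X_n)\Big),\qquad
\varphi_A(\g)=\int_{[V]}\varphi(v\g)\overline{\psi_A(v)}\,dv,
\]
the second for rational $A$. Since $[e_0,e_n]=e_{0n}$ and $[\bar e_0,e_{0n}]=e_n$, we have $\psi_A(hvh^{-1})=\psi_{Ah}(v)$ for $h\in\SL_2$. Let $A_i$ be the matrix whose rows number $i,j,k$ are
\[
(0,-1),\qquad(1,0),\qquad(-1,1).
\]
Then $A_i=A_1\gamma_i$, where $\gamma_i=\mat0{-1}1{-1}^{i-1}$. We say that $\xi_1,\xi_2,\xi_3\in\pi_S$ \emph{match} if there is a $\xi\in\pi_S$ such that
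\begin{equation}\label{eq:match}
\int_{F_S}\Lambda\big(\gamma_ix_0(t)\xi_i\big)\,dt=\Lambda(\xi)\qquad(i=1,2,3)
\end{equation}
for every continuous $(V(F_S),\psi_{A_1})$-equivariant functional $\Lambda$ on $\pi_S$. This condition is purely local.

\begin{theorem}\label{thm:main}
Any vector of $\pi_S$ can be completed, from any of the three positions, to a matching triple $\xi_1,\xi_2,\xi_3$. Given such a triple, a vector $\eta\in\pi^S$ fixed by $Q(\Oh)$, and arbitrary integral ideles $a_1,a_2,a_3$, put
\[
\Phi_i=\D_i^{a_j,a_k}(\xi_i\otimes\eta),\qquad \M_i(a_1,a_2,a_3)=\M(\Phi_i;a_i).
\]
Then the three moments converge absolutely, and
\[
\M_1(a_1,a_2,a_3)=\M_2(a_1,a_2,a_3)=\M_3(a_1,a_2,a_3).
\]
If $\eta$ is fixed by $G(\Oh)$, then $\Phi_i$ is invariant under $K_0(\operatorname{lcm}(a_j,a_k))\subset\GL_2(\Oh)$, so $\M_i$ runs over forms of that level outside $S$.
\end{theorem}

The theorem is assembled from the results of Sections~\ref{sec:spectral} and~\ref{sec:recip} as follows.

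\begin{proof}[Proof of Theorem~\ref{thm:main}]
Row $j$ of $A_ix_0(t)$ is $(1,t)$. So the functionals $\Lambda\circ\gamma_i$ satisfy the hypothesis of Lemma~\ref{lem:vectors} with $X=x_0$ and $Y=x_j$. That lemma produces $\xi$ from any one $\xi_i$, and then the other two vectors from $\xi$.

Proposition~\ref{prop:spectral} gives absolute convergence and $\M_i=\rho_{\Phi_i}(a_i)$. By Theorem~\ref{thm:rho}, this number is independent of $i$.

For the last assertion let $\mathbf t=\nu_j(a_j)\nu_k(a_k)\alpha_0^\vee(d^{-1})$. For $n=j,k$ we have $\mathbf t^{-1}x_n(x)\mathbf t=x_n(xa_n/d)$ and $\mathbf t^{-1}\bar x_n(x)\mathbf t=\bar x_n(xd/a_n)$. Hence $\mathbf t^{-1}\iota_i(K_0)\mathbf t\subset G(\Oh)$.
\end{proof}

To compare with \cite{AK}, let $g$ be a Hecke eigenform in $S_\kappa(\SL_2(\Z))$ and put
\begin{align*}
\mathcal S(p,q;s,\phi)&=\sum_{m,n\ge1}\frac{\lambda_g(m)\lambda_g(n)}{(mn)^s}\sum_{(c,pq)=1}\frac{S(m\bar q,np;c)}{c\sqrt q}\,\phi\Big(\frac{4\pi\sqrt{mnp}}{c\sqrt q}\Big),\\
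\phi^*(x)&=\frac1{2\pi i}\int_{(1-2\re s)}\widetilde\phi(u)\,2^{-u}\,\frac{\Gamma(\frac{\kappa+1}2-s-\frac u2)^2}{\Gamma(\frac{\kappa-1}2+s+\frac u2)^2}\Big(\frac x2\Big)^{u+4s-2}du,
\end{align*}
where $\widetilde\phi$ is the Mellin transform. By \cite[Section~4]{AK}, the left side of \eqref{eq:AK}, correction terms included, is the continuation to $s=\frac12$ of $\zeta^{(pq)}(2s)^2\mathcal S(p,q;s,\phi)$. The superscript indicates omitted Euler factors.

\begin{theorem}\label{thm:AK}
Let $F=\Q$ and $S=\{\infty\}$. Let $p\ne q$ be primes, let $\phi\in C_c^\infty(0,\infty)$, and let $\re s$ be large. There are a space $\pi$ of Eisenstein series, a vector $\eta$ and a matching triple for which
\[
\M_1(p,q,1)=\frac{q^{2s-\frac12}\,\mathcal S(p,q;s,\phi)}{L^{(pq)}(2s,g\times g)},\qquad
\M_2(p,q,1)=\frac{p^{2s-\frac12}\,\mathcal S(q,p;s,\phi^*)}{L^{(pq)}(2s,g\times g)}.
\]
\end{theorem}

For these test functions, $\M_1=\M_2$ is therefore exactly \cite[Theorem~5.1]{AK}, whose continuation to $s=\frac12$ is the main theorem of that paper. Taking $\pi$ cuspidal gives our application.

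\begin{theorem}\label{thm:nonvanishing}
Let $\Pi$ be an automorphic representation of $\GL_8(\A)$ with trivial central character. Suppose that $\Pi$ is cuspidal of orthogonal type, or more generally an isobaric sum of distinct cuspidal representations of orthogonal type. Then $L(\frac12,\Pi\times\sigma)\ne0$ for infinitely many cuspidal representations $\sigma$ of $\PGL_2(\A)$.
\end{theorem}

For example, if $\chi_1,\dots,\chi_8$ are distinct quadratic characters with trivial product, then the eight values $L(\frac12,\sigma\otimes\chi_n)$ are simultaneously nonzero for infinitely many $\sigma$.

\section{The spectral expansion of the Bessel coefficients}\label{sec:spectral}

Here we compute the Fourier coefficients of $\D_i\varphi$ and determine its growth in the cusp. We need root exchange in two forms; compare \cite[Section~7.1]{GRS}.

\begin{lemma}\label{lem:vectors}
Let $\mathbb K$ be $F_S$ or $\A$, and let $X,Y:\mathbb K\to G(\mathbb K)$ be root subgroups. Let $\mathcal V$ be a closed subspace of $\pi_S$ or $\pi$, respectively, that is stable under $X$ and $Y$. Let $\mathcal L$ be the set of continuous functionals on $\mathcal V$ with
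\[
\Lambda(X(t)Y(y)\xi)=\psi(ty)\Lambda(X(t)\xi)\qquad\text{for all }t,y,\xi .
\]
Given either one of $\xi,\xi'\in\mathcal V$, the other can be chosen so that
\[
\int_{\mathbb K}\Lambda(X(t)\xi')\,dt=\Lambda(\xi)\qquad\text{for all }\Lambda\in\mathcal L.
\]
The integrand is always a Schwartz function.
\end{lemma}

\begin{proof}
Let $\xi_0\in\mathcal V$, let $\beta$ be a Schwartz function, and put $\widehat\beta(t)=\int\beta(y)\psi(ty)\,dy$. By moderate growth we may form
\[
\xi'=\int\beta(y)Y(y)\xi_0\,dy,\qquad \xi=\int\widehat\beta(t)X(t)\xi_0\,dt .
\]
This pair works, because $\Lambda(X(t)\xi')=\widehat\beta(t)\Lambda(X(t)\xi_0)$. By the Dixmier--Malliavin theorem \cite{DM}, every vector is a finite sum of vectors of the first kind, and also of the second kind.
\end{proof}

\begin{lemma}\label{lem:exchange}
Let $C\subset G$ be unipotent and let $\chi$ be a character of $[C]$. Let $X,Y$ be root subgroups, not contained in $C$, which normalize $C$ and fix $\chi$. Suppose that $[X(t),Y(y)]\in C$ and $\chi([X(t),Y(y)])=\psi(ty)$. Extend $\chi$ trivially to $CX$ and $CY$, and denote the corresponding Fourier coefficients of $\varphi$ by subscripts. Then
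\[
\varphi_{CX}(\g)=\int_\A\varphi_{CY}(X(t)\g)\,dt .
\]
\end{lemma}

\begin{proof}
For $r\in F$, left invariance under $X(r)$ gives
\[
\varphi_{CY}(X(r)\g)=\int_{F\backslash\A}\varphi_C(Y(y)\g)\psi(-ry)\,dy .
\]
Hence $\varphi_C(\g)=\sum_r\varphi_{CY}(X(r)\g)$. Replace $\g$ by $X(t)\g$ and integrate over $F\backslash\A$. Absolute convergence follows from Lemma~\ref{lem:vectors}.
\end{proof}

Let $A_i^1=A_i$, and let $A_i^0$ be $A_i$ with row $k$ replaced by $(-1,0)$.

\begin{proposition}\label{prop:coeff}
For $m=0,1$ we have
\[
\int_{F\backslash\A}\D_i\varphi\big(\mat1x01h\big)\psi(-mx)\,dx=\int_\A\varphi_{A_i^m}\big(x_0(t)\iota_i(h)\big)\,dt .
\]
\end{proposition}

\begin{proof}
Let $C\subset V$ be the subgroup defined by $X_j=X_k$, and let $\chi$ be the restriction of $\psi_{A_i^m}$. Rows $i,j,k$ of $A_i^mx_0(t)$ are $(0,-1)$, $(1,t)$, $(-1,m-t)$, so $x_0$ fixes $\chi$. Also $[x_0(t),x_j(y)]=x_{0j}(ty)$. Apply Lemma~\ref{lem:exchange} with $X=x_0$ and $Y=x_j$, noting that $CX=U_i\,\iota_i\mat1*01$ and $CY=V$.
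\end{proof}

For the constant term we exchange once more. Let $N'$ be the maximal unipotent subgroup with simple roots
\[
-\alpha_0-\alpha_i,\qquad\alpha_i,\qquad\alpha_0+\alpha_j,\qquad\alpha_0+\alpha_k .
\]
Its roots are the positive roots, with $\alpha_0$ and $\alpha_0+\alpha_i$ negated. For $r\in F$ let $W^r_\varphi$ be the Fourier coefficient along $N'$ for the character $\psi(rX'-X_i+X_{0j}-X_{0k})$, where $X'$ is the coordinate of the first simple root. Then $W^1_\varphi$ is a Whittaker function, and $W^0_\varphi$ factors through the constant term along a conjugate of $P_i$.

We have $[x_{0i}(t),\bar x_0(y)]=x_i(-ty)$. So Lemma~\ref{lem:exchange} applies with $C=V\cap N'$, $\chi=\psi_{A_i^0}$, $X=x_{0i}$ and $Y=\bar x_0$. Here $CX=V$, and $CY$ is $N'$ without its first simple root. Thus the constant term of $\Phi=\D_i\varphi$ is
\begin{equation}\label{eq:constant}
\Phi_0(h)=\int_\A\int_\A\sum_{r\in F}W_\varphi^r\big(x_{0i}(x)x_0(t)\iota_i(h)\big)\,dx\,dt .
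\end{equation}
Let $\Phi_\infty$ be the same iterated integral with only the term $r=0$. It converges by Lemma~\ref{lem:vectors}. It is left invariant under $\mat1\A01$ and under the Borel subgroup $B(F)$ of $\GL_2(F)$. Fix a smooth function $\beta_0$ equal to $0$ on $(0,2]$ and to $1$ on $[3,\infty)$. With $\operatorname{ht}$ the usual height, define
\begin{equation}\label{eq:E}
\E_\Phi(h)=\sum_{\gamma\in B(F)\backslash\GL_2(F)}\beta_0(\operatorname{ht}(\gamma h))\,\Phi_\infty(\gamma h).
\end{equation}
This also covers $\D_i^{b,c}\varphi$, which is $\D_i$ of another vector.

\begin{proposition}\label{prop:spectral}
The function $\Phi-\E_\Phi$ and all its derivatives decay rapidly. The moment $\M(\Phi;a)$ converges absolutely, even with any fixed power of the analytic conductor inserted, and
\[
\M(\Phi;a)=\rho_\Phi(a).
\]
\end{proposition}

\begin{proof}
The element $\mu_i(y)$ fixes the characters used in the two exchanges leading to \eqref{eq:constant}, and
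\[
x_{0i}(x)x_0(t)\mu_i(y)=\mu_i(y)x_{0i}(xy)x_0(ty).
\]
Apply Lemma~\ref{lem:vectors} to the outer integral in \eqref{eq:constant} and then to the inner one. We obtain $\varphi^\flat\in\pi$, independent of $y$, such that
\begin{equation}\label{eq:flat}
(\Phi_0-\Phi_\infty)\mat y001=|y|^{-2}\sum_{r\in F^\times}W^r_{\varphi^\flat}(\mu_i(y)).
\end{equation}
By the same lemma, every $\varphi^\flat\in\pi$ arises from some $\varphi$.

Write $\varphi^\flat$ as a finite sum of convolutions along the root group of $-\alpha_0-\alpha_i$. This root takes the value $y$ on $\mu_i(y)$. So for $|y|\ge1$ the $r$-th term is bounded by a finite sum of expressions $|y|^{O(1)}|\beta(ry)|$ with $\beta$ Schwartz. Hence \eqref{eq:flat} decays rapidly as $|y|\to\infty$. By the Banach--Steinhaus theorem the decay is uniform for $\varphi$ in compact sets, and it therefore holds throughout a Siegel set. Since $\Phi$ has uniform moderate growth, $\Phi-\Phi_0$ also decays rapidly there. The same argument applies to derivatives of $\varphi$, which proves the first assertion.

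The spectral expansion of such a function converges absolutely and locally uniformly, with any power of the conductor inserted \cite[Section~2]{MV}. Take the $a$-th Fourier coefficient of the expansion of $\Phi-\E_\Phi$. One-dimensional representations contribute nothing, and $\E_\Phi$ is orthogonal to cusp forms. This gives $\rho_\Phi(a)-\rho_{\E_\Phi}(a)=\N^d+\N^c$.
\end{proof}

\section{Reciprocity for $\rho_{\Phi_i}(a_i)$}\label{sec:recip}

We now express the three Fourier coefficients by a single integral.

\begin{theorem}\label{thm:rho}
In the setting of Theorem~\ref{thm:main}, let $\xi$ be as in \eqref{eq:match}, and put $\mathbf t=\mu_1(a_1)\mu_2(a_2)\mu_3(a_3)$. Give $\SL_2(\Oh)$ volume one. Then for $i=1,2,3$,
\[
\rho_{\Phi_i}(a_i)=|a_1a_2a_3|^{-3/2}\int_{\SL_2(\A^S)}(\xi\otimes\eta)_{A_1}(h\mathbf t)\,dh .
\]
\end{theorem}

\begin{proof}
Call the integral $I$. For $m$ in the Levi factor of $Q$, define $Am$ by $\psi_{Am}(v)=\psi_A(mvm^{-1})$. A torus element multiplies the two entries of row $n$ by its values under $\alpha_0+\alpha_n$ and $\alpha_n$. As $\eta$ is fixed by $V(\Oh)$, the integrand vanishes unless $A_1h\mathbf t$ has entries in $\Oh$. In particular it has compact support.

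Put $\varphi=\xi_i\otimes\eta$. Apply \eqref{eq:match} to the functional $\xi\mapsto(\xi\otimes\eta)_{A_1}(h\mathbf t)$, and replace $h$ by $\gamma_ih$. Now $\gamma_i$ appears at every place. Since it is rational, $\varphi_{A_1}(\gamma_i\g)=\varphi_{A_i}(\g)$, and so
\[
I=\int_{\SL_2(\A^S)}\int_{F_S}\varphi_{A_i}(x_0(t)h\mathbf t)\,dt\,dh .
\]

The element $\mathbf t_i=\mu_i(a_i)\nu_j(a_j)\nu_k(a_k)=\alpha_0^\vee(a_ja_k)\mathbf t$ lies in the same coset of $\SL_2(\A^S)$ as $\mathbf t$, and $\alpha_0(\mathbf t_i)=a_ja_k/a_i$. The Iwasawa decomposition gives
\[
h\mathbf t=x_0(t')\,\alpha_0^\vee(d^{-1})\,\mathbf t_i\,\mathbf k,\qquad
dh=\Big|\frac{d^2a_i}{a_ja_k}\Big|\,dt'\,d^\times d\,d\mathbf k,
\]
with $t'\in\A^S$, $d\in(\A^S)^\times$ and $\mathbf k\in\SL_2(\Oh)$. The element $\mathbf k$ fixes $\eta$. Rows $i,j,k$ of $A_ix_0(t')\alpha_0^\vee(d^{-1})\mathbf t_i$ are
\[
(0,-d),\qquad(a_k/d,*),\qquad(-a_j/d,*),
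\]
so only integral $d$ dividing $(a_j,a_k)$ contribute. The variables $t$ and $t'$ combine into one adelic variable, and Proposition~\ref{prop:coeff} gives
\[
I=\sum_{d\mid(a_j,a_k)}\Big|\frac{d^2a_i}{a_ja_k}\Big|\int_\A\varphi_{A_i}\big(x_0(t)\,\mathbf t_i\,\alpha_0^\vee(d^{-1})\big)\,dt
=|a_ia_ja_k|^{3/2}\rho_{\Phi_i}(a_i).\qedhere
\]
\end{proof}

\section{Calculations with Eisenstein series and Kloosterman sums}

This section proves Theorem~\ref{thm:AK}. The unfolding and the unramified calculation follow Soudry \cite{So}. We include them because we need exact constants at every prime.

Let $G=\PGSO_8$, write $P_3=MR$, and let $\bar P_3=M\bar R$ be the opposite parabolic subgroup. The group $R$ is abelian, and $r_3$ denotes the $e_3$-coordinate of $r\in R$. Identify $M$ modulo its centre with $\PGL_4$ by means of
\[
E_{12}=-\bar e_2,\qquad E_{23}=e_{02},\qquad E_{34}=-e_1 .
\]
Then $E_{13}=e_0$ and $x_2(x)=1-xE_{21}$. Both $\mu_1(z^{-1})$ and $\nu_2(z)$ map to $\underline z=\diag(z,1,1,1)$. The character $\Delta=2\alpha_0+\alpha_1+\alpha_2+2\alpha_3$ of $M$ has value $z$ on $\mu_1(z)$ and on $\nu_2(z)$, and the modulus character of $R$ is $|\Delta|^3$.

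Let $\Pi=g\boxplus g$, realized on Eisenstein series normalized to have nonzero Whittaker coefficients. It is self-dual and tempered, and its constant terms of types $(1,3)$ and $(3,1)$ vanish. Let $\pi$ be the space of $\Pi$-valued sections with
\[
\xi(\bar rm\g)=|\Delta(m)|^{-s-1}\Pi(m)\xi(\g),
\]
mapped to their Eisenstein series $E(\xi)$. Locally we use the Whittaker model of $\Pi_v$, and $\xi(\g;m)$ is the value of $\xi(\g)$ at $m$. The normalized spherical Whittaker function is $W^\circ$. Since $\re s$ is large, the Eisenstein series and all integrals over subgroups of $R$ converge absolutely.

For primes $\ell\ne p,q$ let $\eta_\ell$ be spherical with $\eta_\ell(1)=W^\circ$. For $\ell=p,q$ let $\eta_\ell$ be supported on $\bar P_3(\Q_\ell)R(\Z_\ell)$ and equal to $W^\circ$ on $R(\Z_\ell)$. Then $\eta=\otimes\eta_\ell$ is fixed by $Q(\widehat\Z)$. At infinity we work in the space $\mathcal V$ of sections that are Schwartz functions on $R$ and vanish off $\bar P_3R$. It is stable under $P_3(\R)$, so Lemma~\ref{lem:vectors} supplies triples in $\mathcal V$ that satisfy \eqref{eq:match} for all equivariant functionals on $\mathcal V$.

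\begin{lemma}\label{lem:unfold}
Let $\xi=\otimes\xi_v$ with $\xi_\infty\in\mathcal V$, and put
\[
\F_v(h)=\int_{U_1\cap R}\xi_v(r\iota_1(h);1)\overline{\theta_1(r)}\,dr .
\]
Then $\rho_{\D_1E(\xi)}(1)=\sum_{z\in\Q^\times}\prod_vO(z,\xi_v)$, where
\begin{equation}\label{eq:orbital}
O(z,\xi_v)=\int_{\Q_v}\F_v\mat1x0z\psi(-x)\,dx
=|z|^{s-1}\int_R\xi_v\big(r;\underline z\,x_2(r_3)\big)\overline{\psi_{A_1}(r)}\,dr .
\end{equation}
\end{lemma}

\begin{proof}
By the support of $\xi_\infty$, only the open orbit of $U_1\iota_1(\PGL_2)$ on $\bar P_3\backslash G$ contributes to $\D_1E(\xi)$. Its stabilizer is $(U_1\cap M)\iota_1(\bar B)$, with $\bar B$ lower triangular. In $\PGL_4$, the group $U_1\cap M$ consists of the upper unipotent matrices with $u_{12}=0$, and $\theta_1=\psi(u_{23}+u_{34})$ on it. Expand along $u_{12}$. The constant term vanishes, and we obtain the Poincar\'e series
\[
\D_1E(\xi)(h)=\sum_{\gamma\in\bar N(\Q)\backslash\PGL_2(\Q)}\prod_v\F_v(\gamma h),\qquad
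\F_v\big(\mat10x1h\big)=\psi(-x)\F_v(h),
\]
where $\bar N$ is the unipotent radical of $\bar B$. In its first Fourier coefficient the small Bruhat cell drops out, again by the support of $\xi_\infty$. The large cell gives the stated sum. For the second formula in \eqref{eq:orbital}, write $\iota_1\mat1x0z=\mu_1(z^{-1})x_2(x)x_3(x)$ and move the first two factors to the left of $r$. The Jacobian is $|z|^{-2}$.
\end{proof}

The functional
\[
\Lambda_z(\xi)=|z|^{s-1}\int_R\int_{\Q_v}\xi\big(r;\underline z\,x_2(x)\big)\,dx\ \overline{\psi_{A_1}(r)}\,dr
\]
is $(V,\psi_{A_1})$-equivariant. Replacing $\xi$ by $x_0(t)\xi$ and conjugating $r$ multiplies the integrand by $\psi(t(r_3-x))$. Fourier inversion therefore gives
\begin{equation}\label{eq:inversion}
O(z,\xi)=\int_{\Q_v}\Lambda_z(x_0(t)\xi)\,dt .
\end{equation}

To treat $\D_2$, let $\epsilon$ be the involution of $G$ that exchanges $e_1$ and $e_2$, fixes $e_3$ and negates $e_0$, with the same action on the $\bar e_n$. It exchanges $(U_1,\theta_1,\iota_1,\nu_1)$ and $(U_2,\theta_2,\iota_2,\nu_2)$, so $\D_2\varphi=\D_1(\varphi\circ\epsilon)$. Put
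\[
\mathbf w=\mat0{-1}10=\gamma_2x_0(1),\qquad\vartheta=\operatorname{Ad}(\mathbf w)\circ\epsilon .
\]
Then $\vartheta$ acts by $e_1\leftrightarrow-e_{02}$, $e_2\leftrightarrow-e_{01}$, $e_3\leftrightarrow-e_{03}$ and $e_0\leftrightarrow\bar e_0$. So it fixes $\psi_{A_1}$, and on $\PGL_4$ it is $m\mapsto J\,{}^tm^{-1}J^{-1}$ with $J=\diag(1,J_3)$. Here $J_n$ is antidiagonal with entries $1,-1,1,\dots$. Put
\[
W^\vartheta(m)=W(J_4\,{}^tm^{-1}J^{-1}),\qquad\xi^\vartheta(\g)=\xi(\vartheta\g)^\vartheta .
\]
Then $E(\xi)\circ\epsilon=E((\mathbf w\xi)^\vartheta)$, and $(\mathbf w\eta_\ell)^\vartheta=\eta_\ell$ for every $\ell$.

For unitary $\chi$ and $0<\re w<1$, consider the absolutely convergent integral
\[
\Psi(w,W,\chi)=\iint W(\underline z\,x_2(x))\chi(z)|z|^{w-3/2}\,dx\,d^\times z .
\]
The local functional equation for $\GL_4\times\GL_1$ \cite{JPSS,Ja} takes the form
\begin{equation}\label{eq:FE}
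\Psi(1-w,W^\vartheta,\chi^{-1})=\gamma(w,\Pi_v\otimes\chi)\,\Psi(w,W,\chi).
\end{equation}
Indeed, in the notation of \cite{JPSS} we have $W^\vartheta(\underline z\,x_2(x))=\widetilde W(\underline{-z}\,x_2(x)w_{4,1})$. The resulting sign $\chi(-1)$ cancels the factor $\chi(-1)^3$ found there.

\begin{lemma}\label{lem:unram}
Let $\ell\ne p,q$ and $\xi_\ell=\eta_\ell$. With $c,d,m,n,N$ running over powers of $\ell$, we have
\[
O(z,\eta_\ell)=\sum_{c:\ zc^2\in\Z_\ell}\F_\ell\mat100{zc^2}S(zc^2,1;c)
\]
and
\[
\F_\ell\mat100N=\frac1{L_\ell(2s,g\times g)}\sum_{\substack{mn=Nd^2\\ d\mid(m,n)}}\frac{d\,\lambda_g(m)\lambda_g(n)}{(mn)^{s+1/2}} .
\]
\end{lemma}

\begin{proof}
The function $\F_\ell$ is right $\GL_2(\Z_\ell)$-invariant, so it vanishes at $\mat100z$ unless $z\in\Z_\ell$. For $|x|>1$ we have $\mat1x0z\in\mat10{z/x}1\mat x00{z/x}\GL_2(\Z_\ell)$. This proves the first formula.

Write $\F_\ell\mat100N=N^{-1/2}b(N)$ and $\tau_u(N)=\sum_{de=N}(d/e)^u$. Define $O^0$ and $\Lambda^0_z$ with $A_1^0$ in place of $A_1$, which deletes $\psi(-x)$ from \eqref{eq:orbital}. The Kloosterman sums become Ramanujan sums, and hence
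\[
Z:=\int O^0(z,\eta_\ell)|z|^{w-s-1/2}\,d^\times z=(1-\ell^{2w-2s-1})\sum_Nb(N)\tau_{w-s}(N).
\]

We evaluate $Z$ a second way. In the analogue of \eqref{eq:inversion} the integrand is constant on $\Z_\ell$, and it vanishes elsewhere because $x_2(\Z_\ell)$ fixes $\eta_\ell$. Thus $O^0(z,\eta_\ell)=\Lambda_z^0(\eta_\ell)$. Apply \eqref{eq:FE} and substitute $\vartheta r$ for $r$, which turns $\psi_{A_1^0}(r)$ into $\psi(r_3)$. We get
\[
\gamma(w,\Pi_\ell)Z=\int_R\Psi(1-w,\eta_\ell(r),1)\psi(-r_3)\,dr
=\iint\mathcal J(\nu_2(z)x_2(x))|z|^{s-w-5/2}\,dx\,d^\times z .
\]
Here $\mathcal J(\g)=\int_R\eta_\ell(r\g;1)\psi(-r_3)\,dr$ is the spherical Jacquet integral for the simple roots $-\alpha_2$, $\alpha_0+\alpha_2$, $\alpha_1$, $\alpha_3$. Its right invariance under $x_0(\Z_\ell)$ confines $x$ to $\Z_\ell$.

In this ordering $\nu_2$ is the highest weight of an eight-dimensional orthogonal representation of the dual group. Its $L$-function at $u$ is $L_\ell(u+s-\frac12,\Pi)L_\ell(u-s+\frac12,\Pi)$, and the multiples of $\nu_2$ give its spaces of harmonic polynomials. The Casselman--Shalika formula \cite{CS}, including the value $\mathcal J(1)=L_\ell(2s,\Pi,\wedge^2)^{-1}$, now yields
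\[
\gamma(w,\Pi_\ell)Z=(1-\ell^{2w-2s-1})\frac{L_\ell(2s-w,\Pi)L_\ell(1-w,\Pi)}{L_\ell(2s,\Pi,\wedge^2)} .
\]
Since $L_\ell(2s,\Pi,\wedge^2)=\zeta_\ell(2s)^2L_\ell(2s,g\times g)$, comparison of the two evaluations gives
\[
\sum_Nb(N)\tau_{w-s}(N)=\frac{L_\ell(w,\Pi)L_\ell(2s-w,\Pi)}{L_\ell(2s,\Pi,\wedge^2)}
=\frac1{L_\ell(2s,g\times g)}\Big(\sum_m\frac{\lambda_g(m)\tau_{w-s}(m)}{m^s}\Big)^2 .
\]
Expand the square by the Hecke relation for $\tau_{w-s}$ and compare coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AK}]
By the theory of the Kirillov model there is a $W\in\Pi_\infty$ for which $|z|^{s-1}W(\underline z)$ equals $\sqrt z\,\phi(4\pi\sqrt z)$ for $z>0$ and vanishes for $z<0$. Define $\xi_1\in\mathcal V$ by $\xi_1(r)=\beta(r)\Pi(x_2(-r_3))W$, where $\beta\in C_c^\infty(R)$ and $\int\beta\overline{\psi_{A_1}}=1$. Then $O(z,\xi_1)=|z|^{s-1}W(\underline z)$.

At $p$ and $q$ put $\mathcal K(z)=|z|^{s-1}W^\circ(\underline z)$. On powers of the prime, $\mathcal K(N)=N^{-s-1/2}\sum_{mn=N}\lambda_g(m)\lambda_g(n)$. Formula \eqref{eq:orbital} gives
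\[
O(z,\mu_1(p)\eta_p)=p^{-1}\mathcal K(z/p),\qquad O(z,\nu_2(q)\eta_q)=q^{2s-3}\mathcal K(qz).
\]
The normalizations in $\M_1=\rho_{\Phi_1}(p)$ contribute $p^{1/2}q^{5/2}$. By Lemmas~\ref{lem:unfold} and~\ref{lem:unram} and the twisted multiplicativity of Kloosterman sums, $L^{(pq)}(2s,g\times g)\M_1$ equals
\[
q^{2s-\frac12}\sum_{m,n\ge1}\frac{\lambda_g(m)\lambda_g(n)}{(mn)^s}\sum_{\substack{(cd,pq)=1\\ d\mid(m,n)}}\frac{d\,S(mnp\bar q/d^2,1;c)}{cd\sqrt q}\,\phi\Big(\frac{4\pi\sqrt{mnp}}{cd\sqrt q}\Big).
\]
Selberg's identity $S(m,n;c)=\sum_{d\mid(m,n,c)}d\,S(mn/d^2,1;c/d)$ turns this into $q^{2s-1/2}\mathcal S(p,q;s,\phi)$.

Complete $\xi_1$ to a matching triple in $\mathcal V$, with $\xi$ as in \eqref{eq:match}. Applying $\epsilon$, we see that $\M_2$ is given by the same calculation with $p,q$ exchanged and with archimedean factor $O(z,(\mathbf w\xi_2)^\vartheta)$. We have $x_0(t)(\mathbf w\xi_2)^\vartheta=(\gamma_2x_0(1-t)\xi_2)^\vartheta$. So \eqref{eq:match} and \eqref{eq:inversion} give
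\[
O(z,\xi_1)=\Lambda_z(\xi),\qquad O(z,(\mathbf w\xi_2)^\vartheta)=\Lambda_z(\xi^\vartheta).
\]
By \eqref{eq:FE}, for both $\chi=1$ and $\chi=\operatorname{sgn}$,
\[
\int\Lambda_z(\xi^\vartheta)\chi(z)|z|^{\frac12-w-s}d^\times z
=(2\pi)^{4w-2}\frac{\Gamma(\frac{\kappa+1}2-w)^2}{\Gamma(\frac{\kappa-1}2+w)^2}\int\Lambda_z(\xi)\chi(z)|z|^{w-s-\frac12}d^\times z .
\]
The right side does not depend on $\chi$, so $\Lambda_z(\xi^\vartheta)=0$ for $z<0$. Mellin inversion with $w=s+\frac u2$ shows that $\Lambda_z(\xi^\vartheta)=\sqrt z\,\phi^*(4\pi\sqrt z)$ for $z>0$.
\end{proof}

\section{Oldforms and nonvanishing}

Now let $G=\GSO_8$. Number the roots so that $\alpha_1=\varepsilon_1-\varepsilon_2$, $\alpha_0=\varepsilon_2-\varepsilon_3$ and $\alpha_2,\alpha_3=\varepsilon_3\mp\varepsilon_4$, and choose $\mu_1$ with values in $\SO_8$. Then $\omega_1=1$, and $\langle\D_1\varphi,f\rangle$ is the usual Bessel period for $\SO_8\times\SO_3$. Let $\pi$ be irreducible, cuspidal and globally generic. We will see that the oldforms in $\M_1(1,b,1)$ are too small to account for $\M_2(1,b,1)$.

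Write $\Phi_\sigma$ for the component of $\Phi$ in a cuspidal or unitary Eisenstein representation $\sigma$. We identify a prime $\p\notin S$ with a uniformizer, and in this section $q$ is its norm.

\begin{lemma}\label{lem:old}
Let $\varphi\in\pi$ be fixed by $G(\Oh)$, let $\p\nmid b$, and put $\Phi=\D_1^{b,1}\varphi$ and $\Phi'=\D_1^{b\p,1}\varphi$. If $q$ is sufficiently large in terms of $\pi$ and $\sigma$ is unramified at $\p$, then
\[
|\rho_{\Phi'_\sigma}(1)|\ll q^{-1/65}|\rho_{\Phi_\sigma}(1)|
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\lambda$ be one of the minuscule cocharacters $\nu_2$ and $\nu_2+\mu_1$, and put $K=G(\mathcal O_\p)$. The Hecke operator $K\lambda(\p)K$ has eigenvalue $q^3t_\lambda$, where $t_\lambda$ is the trace of the Satake parameter in a half-spin representation of the dual group.

To bound $t_\lambda$ we use triality as in \cite{CG}. The half-spin representation maps into $\GSO_8(\C)$, and is dual to a homomorphism $\GSpin_8\to G$ that is an isogeny on derived groups. The pullback of $\pi$ has a generic cuspidal constituent. By \cite{AS}, this constituent transfers to an isobaric sum of unitary cuspidal representations on $\GL_8$. The bound of \cite{LRS} gives $|t_\lambda|\le8q^{1/2-1/65}$ for almost all $\p$.

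Next we apply $\D_1$ to the Hecke eigenvalue equation. Let $K'$ be the group of integral points of the Levi factor belonging to $U_1$. The set $K\lambda(\p)K/K$ is the disjoint union of the $U_1(\mathcal O_\p)$-orbits of the elements $m\in K'\lambda'(\p)K'/K'$. Here $\lambda'$ runs over the Weyl conjugates of $\lambda$, modulo the Weyl group of the Levi factor. Modulo the centre, $\lambda'$ has all coordinates $\pm\frac12$.

The orbit of $m$ contributes only if $\theta_1$ is trivial on $mU_1(\mathcal O_\p)m^{-1}$. This forces $\langle\alpha_1,\lambda'\rangle\ge0$. Taking the determinant of the $2\times2$ part of $\theta_1$ shows that it also forces $\langle2\alpha_0+\alpha_2+\alpha_3,\lambda'\rangle\ge0$. Thus the first two coordinates of $\lambda'$ are $\frac12$, and only the class of $\lambda$ survives. It gives $q+1$ elements $m$, permuted transitively by $\iota_1(\GL_2(\mathcal O_\p))$, each with an orbit of size $q^5$.

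Let $\mathbf P$ be the projection onto $\GL_2(\mathcal O_\p)$-fixed vectors, let $\mathbf a=\mat\p001$, and put $\delta=q^{1/2}/(q+1)$. We have shown that
\[
\mathbf P\Phi'=\delta\,t_{\nu_2}\Phi,\qquad\mathbf P\mathbf a\Phi'=\delta\,t_{\nu_2+\mu_1}\Phi .
\]
Since $\Phi'_\sigma$ is fixed by $K_0(\p)$, it equals $u_1+\mathbf a^{-1}u_2$ with $u_1,u_2$ spherical at $\p$. Both operators $\mathbf P\mathbf a^{\pm1}$ act on spherical vectors by $r=\delta\lambda_\sigma(\p)$, and $|r|\le\frac12$ for large $q$ by \cite{LRS}. Solving the two equations gives
\[
u_1=\delta\,\frac{t_{\nu_2}-r\,t_{\nu_2+\mu_1}}{1-r^2}\,\Phi_\sigma .
\]
The first Fourier coefficient of $\mathbf a^{-1}u_2$ is zero, so the bound follows.
\end{proof}

\begin{proposition}\label{prop:periods}
Infinitely many cuspidal representations $\sigma$ of $\PGL_2(\A)$ have a nonzero Bessel period with $\pi$.
\end{proposition}

\begin{proof}
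We first find $\varphi$ with $\rho_{\D_1\varphi}(1)\ne0$. Otherwise every $\D_1\varphi$ equals its constant term. It is then left invariant under $\mat1\A01$ and $\GL_2(F)$, hence under $\SL_2(\A)$, and rapid decay makes it zero. By \eqref{eq:flat}, $\sum_{r\ne0}W^r_{\varphi^\flat}$ vanishes for every $\varphi^\flat\in\pi$. So does its Fourier coefficient $W^1_{\varphi^\flat}$, contrary to genericity.

Suppose that the proposition is false. Choose $S$ so large that $\varphi=\xi_1\otimes\eta$ with $\eta$ spherical, and that every cuspidal $\sigma$ with a nonzero period is unramified outside $S$. Complete $\xi_1$ to a matching triple and put $T(b)=\M_1(1,b,1)$. Then $T(1)\ne0$. An Eisenstein representation of $\PGL_2$ with a $K_0(\p)$-fixed vector is unramified at $\p$. So Lemma~\ref{lem:old} applies to every term of the moment, and absolute convergence gives
\begin{equation}\label{eq:small}
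T(\p)\to0,\qquad T(\p\p')\to0
\end{equation}
as the norms of distinct primes $\p,\p'$ tend to infinity.

By Theorem~\ref{thm:main} we also have $T(b)=\M_2(1,b,1)$, that is,
\[
T(b)=\sum_{\sigma\text{ cuspidal}}c(\sigma)\lambda_\sigma(b)+\sum_{de=b}\omega_2(e)\,\widehat c(d/e),\qquad
\widehat c(y)=\int c(\chi)\chi(y)\,d\chi .
\]
The coefficients $c$ do not depend on $b$, and they are integrable against any power of the conductor $C(\sigma)$. By the Riemann--Lebesgue lemma, $\widehat c$ is a continuous function on $\A^\times/F^\times$ vanishing at infinity. Hence \eqref{eq:small} implies $\sum_\sigma c(\sigma)\lambda_\sigma(\p)\to0$.

Fix a cuspidal $\sigma_0$. Multiply the last sum by $\overline{\lambda_{\sigma_0}(\p)}q^{-s}$, sum over $\p$, divide by $\log\frac1{s-1}$, and let $s\to1^+$. The limit is $0$ by Cauchy--Schwarz. By Rankin--Selberg orthogonality it is also $c(\sigma_0)$. Passing to the limit termwise is justified by the convexity bound, which gives, for $1<s<2$,
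\[
\sum_{\p\notin S}|\lambda_\sigma(\p)|^2q^{-s}\le\log L^S(s,\sigma\times\widetilde\sigma)\le\log\frac1{s-1}+O(\log2C(\sigma)).
\]
Thus every cuspidal coefficient vanishes, and $\widehat c(1)=T(1)\ne0$.

The group of idele classes of norm one is compact, and the number of primes with norm in $[X,2X]$ is unbounded. So there are pairs of distinct primes $\p,\p'$, with norms tending to infinity, such that $\p/\p'\to1$ in $\A^\times/F^\times$. Along these pairs
\[
|T(\p\p')|=\big|\omega_2(\p')\,\widehat c(\p/\p')+\omega_2(\p)\,\widehat c(\p'/\p)\big|+o(1)\longrightarrow2|T(1)|,
\]
contradicting \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
By automorphic descent \cite{GRS}, $\Pi$ is the transfer of a globally generic cuspidal representation of the split group $\SO_8$. Cusp forms on $\SO_8$ extend to $\GSO_8$ \cite{LS}. Hence there is a globally generic unitary cuspidal $\pi$ on $\GSO_8$ such that the constituents of its restriction to $\SO_8$ all have parameter $\Pi$. By Proposition~\ref{prop:periods}, infinitely many cuspidal $\sigma$ have a nonzero Bessel period with one of these constituents. Jiang and Zhang \cite[Theorem~5.7]{JZ} prove that if cuspidal representations of $\SO_8$ and $\SO_3$ with generic parameters $\Pi$ and $\sigma$ have a nonzero Bessel period, then $L(\frac12,\Pi\times\sigma)\ne0$.
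\end{proof}

\end{document}
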